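\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\bigo}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\avg}{\mathop{\mathbb{E}}_{|\zeta|=\rho}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\begin{document}

\title{A short proof of the geodesic restriction bound for arithmetic spherical harmonics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi$ be an $L^2$-normalized spherical harmonic of degree $\ell$ on $S^2$ that is an eigenfunction of the Hecke operators. Sanchez Garza proved that $\|\psi|_{\mathcal{C}_D}\|_{L^2}\ll_{D,\varepsilon}\ell^{\varepsilon}$, where $\mathcal{C}_D$ is the union of the geodesics attached to a fundamental discriminant $D<0$. His argument passes through Waldspurger's formula and a moment of central $L$-values. We give a short classical proof that uses neither, and that reduces the problem to summing a Gaussian over the lattice points near a line. The position of the geodesic plays no role, so the bound holds uniformly for all great circles.
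\end{abstract}

\maketitle

\section{Introduction}\label{Introduction}

Let $\psi$ be an $L^2$-normalized Laplacian eigenfunction with eigenvalue $\lambda^2$ on a compact Riemannian surface. The extent to which $\psi$ concentrates along a geodesic segment $\gamma$ is measured by $\|\psi|_\gamma\|_{L^2}$. Following work of Reznikov \cite{Rez} on hyperbolic surfaces, Burq, G\'erard, and Tzvetkov \cite{BGT} proved that this norm is always $O(\lambda^{1/4})$. Highest weight spherical harmonics attain this bound.

More can be said for eigenfunctions of Hecke operators. On compact arithmetic hyperbolic surfaces, Marshall \cite{Mar} used amplification to lower the exponent to $3/14+\varepsilon$ for every segment. On special geodesics, the restricted norm is a moment of $L$-functions. This was exploited on the modular surface by Ghosh, Reznikov, and Sarnak \cite{GRS} and by Ali \cite{Ali}, and on the sphere by Magee \cite{Mag} and by Sanchez Garza \cite{SG}. Our purpose is to give a simpler proof of the main theorem of \cite{SG}, whose setting we now recall.

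Let $B(\R)$ be the Hamiltonian quaternions with their Euclidean norm $|\cdot|$, and let $\bigo$ be the Hurwitz order, spanned over $\Z$ by $\mathbf{i}$, $\mathbf{j}$, $\mathbf{k}$, and $\frac12(1+\mathbf{i}+\mathbf{j}+\mathbf{k})$. View $S^2$ as the set of pure quaternions of norm $1$. A nonzero quaternion $v$ acts on functions on $S^2$ by $(R(v)\varphi)(u):=\varphi(v^{-1}uv)$, and the Hecke operators are
$$T_n:=\frac1{24}\sum_{\alpha\in\bigo,\ |\alpha|^2=n}R(\alpha).$$
They are self-adjoint, they commute, and they map the space $H_\ell$ of spherical harmonics of degree $\ell$ into its subspace $H_\ell^{\bigo^\times}$ of $\bigo^\times$-invariants. A \textit{Hecke eigenfunction} is a joint eigenfunction in $H_\ell^{\bigo^\times}$ of the $T_n$ with $n$ odd.

Write $\gamma_\xi$ for the great circle with pole $\xi\in S^2$. Given a fundamental discriminant $D<0$ with $D\not\equiv1\pmod 8$, put $n_D=-D/4$ if $4\mid D$ and $n_D=-D$ otherwise. Then $\mathcal{C}_D$ is the image in $\bigo^\times\backslash S^2$ of the finitely many circles $\gamma_\xi$ with $\sqrt{n_D}\,\xi\in\Z^3$.

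\begin{theorem}\label{MainTheorem}
For every $\varepsilon>0$ and every $L^2$-normalized Hecke eigenfunction $\psi$ of degree $\ell\geq1$,
\begin{equation}\label{Uniform}
\sup_{\xi\in S^2}\|\psi|_{\gamma_\xi}\|_{L^2}\ll_\varepsilon\ell^\varepsilon.
\end{equation}
In particular, $\|\psi|_{\mathcal{C}_D}\|_{L^2}\ll_{D,\varepsilon}\ell^\varepsilon$ for every $D$ as above.
\end{theorem}

The second assertion is \cite[Thm. 1.1]{SG}. It follows from \eqref{Uniform} by summing over the circles that make up $\mathcal{C}_D$. The uniform bound \eqref{Uniform} appears to be new.

\begin{remarks}$ $
\begin{enumerate}
\item[(1)] We use three deep facts: the Eichler--Jacquet--Langlands correspondence, Deligne's bound, and the Hoffstein--Lockhart bound. All three are also used in \cite{SG}, and none concerns geodesics. We do not need ad\`eles, class groups, CM forms, Waldspurger's formula and its local factors, or the approximate functional equation. The cases $D=-3,-4$ require no separate treatment.

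\item[(2)] The proof rests on an exact formula, Proposition \ref{Formula}. One side is the mass of the Fourier modes of $\psi$ that concentrate near $\gamma_\xi$. The other is a sum over $\alpha\in\bigo$ of Hecke eigenvalues against a Gaussian, which confines $\alpha$ to a tube of bounded width around a line. We estimate this sum by the triangle inequality. Such a tube contains $O(1)$ lattice points per unit length whatever its direction, and this is the source of the uniformity in $\xi$.

\item[(3)] The idea of expressing a quaternionic form through its Hecke eigenvalues, by pairing a theta series with a newform and unfolding the inner product, is due to Nelson \cite{Nel}, who used it for numerical computation on Shimura curves. Theta series have also been used to bound sup-norms; see \cite{KNS}. As in \cite{SG}, we begin with a dyadic decomposition of the Fourier modes and end with Deligne's bound and a lattice point count. What we add is the choice of objects to pair: a Gaussian with a complex center, and the Cohen--Kuznetsov series of the newform. The latter is a coherent state in the sense of Barut and Girardello \cite{BG}.

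\item[(4)] Blair and Sogge \cite[Cor. 1.2]{BS} showed that, on a compact surface, restriction bounds $O_\varepsilon(\lambda^\varepsilon)$ that are uniform over unit geodesic segments imply $L^4$-bounds $O_\varepsilon(\lambda^\varepsilon)$. Hence \eqref{Uniform} also gives $\|\psi\|_{L^4(S^2)}\ll_\varepsilon\ell^\varepsilon$. For the modular surface, the corresponding $L^4$-bound is due to Ki \cite{Ki}.
\end{enumerate}
\end{remarks}

Section \ref{Background} collects standard material on spherical harmonics and modular forms, and Section \ref{Proof} contains the proof of Theorem \ref{MainTheorem}. Implied constants are absolute unless we indicate otherwise.

\section{Background}\label{Background}

\subsection{Spherical harmonics}\label{Harmonics}

Fix $\xi\in S^2$ and $\sigma>0$. Embed $B(\R)$ in $M_2(\C)$ so that $\xi\mapsto\mathrm{diag}(i,-i)$. The unit quaternions become $\mathrm{SU}(2)$, and $H_d$ becomes the representation $\mathrm{Sym}^{2d}\C^2$. Thus $H_d$ has an orthonormal basis $\{Y_d^m:|m|\leq d\}$ with $R(e^{\xi\theta})Y_d^m=e^{2im\theta}Y_d^m$. The matrix $a=\mathrm{diag}(e^\sigma,e^{-\sigma})$ acts on $\mathrm{Sym}^{2d}\C^2$ as the positive operator $A$ given by
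$$AY_d^m:=e^{2m\sigma}Y_d^m.$$
If $v\in B(\R)$ has components $v_0$ and $v_1$ along $1$ and $\xi$, then $av$ has determinant $|v|^2$ and trace $2\tau(v)$, where
$$\tau(v):=v_0\cosh\sigma+iv_1\sinh\sigma.$$
Let $U_{k-1}(\cos\omega)=\sin(k\omega)/\sin\omega$ be the Chebyshev polynomials. The character formula for $\mathrm{Sym}^{2d}\C^2$ then reads
\begin{equation}\label{Character}
\tr\big(AR(v)\mid H_d\big)=U_{2d}\big(\tau(v)/|v|\big).
\end{equation}

\subsection{Modular forms}

We write $z=x+iy\in\HH$, $e(z)=e^{2\pi iz}$, and $\mathrm{d}\mu=y^{-2}\dd x\dd y$. In weight $k$ we put $\langle g,f\rangle=\int_{\Gamma_0(2)\backslash\HH}y^kg\overline f\dd\mu$.

Let $\B$ be an orthonormal basis of $\bigoplus_{d\geq0}H_d^{\bigo^\times}$ consisting of spherical harmonics that are eigenfunctions of all the $T_n$. For $\varphi\in\B$ of degree $d$, define $\nu_\varphi$, the real numbers $\lambda_\varphi(n)$, and $f_\varphi$ by
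$$\nu_\varphi:=2d+1,\qquad T_n\varphi=\sqrt n\,\lambda_\varphi(n)\varphi,\qquad f_\varphi(z):=\frac{\delta_{d,0}}{24}+\sum_{n\geq1}\lambda_\varphi(n)n^{\nu_\varphi/2}e(nz).$$
Trivially, $\lambda_\varphi(n)\ll n^2$. The $\alpha\in\bigo$ with $|\alpha|^2$ even form the two-sided ideal $(1+\mathbf i)\bigo$, so $T_{2n}=T_2T_n$ and $T_4=T_1$. Hence there is a sign $\eta_\varphi=\pm1$ such that
\begin{equation}\label{AtTwo}
\sqrt2\,\lambda_\varphi(2n)=\eta_\varphi\lambda_\varphi(n)\quad\text{for all }n\geq1.
\end{equation}
The arithmetic results that we quote are the following.

\begin{theorem}\label{Inputs}
Let $\varphi\in\B$ be nonconstant and put $\nu=\nu_\varphi$.
\begin{enumerate}
\item[(1)] \textup{(\cite{Eic}, \cite{JL}, \cite[Thm. 3]{AL})} The function $f_\varphi$ is a cuspidal newform of weight $\nu+1$ on $\Gamma_0(2)$, with eigenvalue $-\eta_\varphi$ under the Fricke involution $z\mapsto-1/(2z)$. The numbers $\lambda_\varphi(n)$ with $n$ odd determine $\varphi$ among the elements of $\B$ of its degree. In particular, distinct elements of the same degree give orthogonal newforms.
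\item[(2)] \textup{(\cite{Del})} We have $\lambda_\varphi(n)\ll_\varepsilon n^\varepsilon$.
\item[(3)] \textup{(Rankin--Selberg and \cite{HL})} We have
$$\mathcal L_\varphi:=\frac{(4\pi)^\nu}{\nu!}\langle f_\varphi,f_\varphi\rangle\asymp L(1,\mathrm{Ad}(f_\varphi))\gg_\varepsilon\nu^{-\varepsilon}.$$
\end{enumerate}
\end{theorem}

For constant $\varphi$, the function $f_\varphi$ is the Eisenstein series $(2E_2(2z)-E_2(z))/24$ of weight $2$ on $\Gamma_0(2)$. Its Fricke eigenvalue is $-1$, which again equals $-\eta_\varphi$.

\subsection{Raising operators}

Let $\mathcal D=\frac1{2\pi i}\frac{\partial}{\partial z}$. The Maass--Shimura operator $\partial=\mathcal D-\frac{k}{4\pi y}$ takes weight $k$ to weight $k+2$ and commutes with the slash action of $\SL_2(\R)$. If $f$ is holomorphic of weight $\nu+1$, then induction on $j$ gives the Cohen--Kuznetsov identity (see \cite[\S5.2]{Zag})
\begin{equation}\label{CK}
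\sum_{j\geq0}\frac{\partial^jf(z)}{j!\,(j+\nu)!}t^j=e^{-t/(4\pi y)}\sum_{j\geq0}\frac{\mathcal D^jf(z)}{j!\,(j+\nu)!}t^j.
\end{equation}
The adjoint of $\partial$ is $\partial^*=\frac{y^2}{2\pi i}\frac{\partial}{\partial\overline z}$. It multiplies the right hand side of \eqref{CK} by $t/(4\pi)^2$, so $\partial^*f=0$ and $\partial^*\partial^jf=(4\pi)^{-2}j(j+\nu)\partial^{j-1}f$.

Now let $f$ be a cusp form and $g$ a holomorphic modular form on $\Gamma_0(2)$, and suppose that $\partial^{j'}g$ and $\partial^jf$ have the same weight. Repeated integration by parts gives
\begin{equation}\label{RaisedNorm}
\langle\partial^{j'}g,\partial^jf\rangle=\begin{cases}\dfrac{j!\,(j+\nu)!}{(4\pi)^{2j}\,\nu!}\langle g,f\rangle&\text{if }j'=j,\\[2mm] 0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{Unfolding}

The next lemma computes the integral of an automorphic function from its constant term. It is an instance of the method of \cite[\S5]{Nel}.

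\begin{lemma}\label{Unfolding}
There is a continuous function $h(y)\ll e^{-1/y}$ on $(0,\infty)$ with the following property. If $\Phi$ is bounded, continuous, and $\Gamma_0(2)$-invariant, and $\Phi(-1/(2z))=\eta\Phi(z)$ with $\eta=\pm1$, then
$$\int_{\Gamma_0(2)\backslash\HH}\Phi\dd\mu=\int_0^\infty\big(h(y)+\eta h(2y)\big)\Phi_0(y)\frac{\mathrm{d}y}{y^2},\qquad\text{where }\Phi_0(y):=\int_0^1\Phi(x+iy)\dd x.$$
\end{lemma}

\begin{proof}
Put $g(t)=(2\pi t^2-1)e^{-\pi t^2}$ and $h(y)=\sum_{m\neq0}g(m/\sqrt y)$. The bound for $h$ is clear when $y\leq1$. When $y\geq1$, it holds because $g$ has bounded variation and integral zero.

Let $Q=|cz+d|^2/y$. Poisson summation over $(c,d)\in\Z^2$ gives $\sum e^{-\pi tQ}=t^{-1}\sum e^{-\pi Q/t}$. Differentiating at $t=1$ and separating the term $(0,0)$, we find
$$1=\sum_{(c,d)\neq(0,0)}(2\pi Q-1)e^{-\pi Q}=\sum_{M\in\Gamma_\infty\backslash\SL_2(\Z)}h(\mathrm{Im}(Mz)),$$
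where $\Gamma_\infty$ is the stabilizer of $\infty$. The trace of $\Phi$ to $\SL_2(\Z)$ is
$$\Phi(z)+\Phi\Big(\frac{-1}{z}\Big)+\Phi\Big(\frac{-1}{z+1}\Big)=\Phi(z)+\eta\Phi\Big(\frac z2\Big)+\eta\Phi\Big(\frac{z+1}2\Big),$$
with constant term $\Phi_0(y)+2\eta\Phi_0(y/2)$. Integrate the trace over $\SL_2(\Z)\backslash\HH$ against the above expansion of $1$, unfold, and replace $y$ by $2y$ in the second term.
\end{proof}

\subsection{Bessel functions}

For $k\geq0$, let $I_k(t)=I_{-k}(t)=\sum_{j\geq0}\frac{(t/2)^{k+2j}}{j!\,(j+k)!}$. The only other fact about Bessel functions that we need is the generating series
\begin{equation}\label{Generating}
e^{t\cos\omega}=\sum_{k\in\Z}I_k(t)e^{ik\omega}\qquad(t,\omega\in\C).
\end{equation}
Differentiating it in $\omega$ gives Gegenbauer's expansion
\begin{equation}\label{Gegenbauer}
\sum_{k\geq1}kI_k(t)U_{k-1}(w)=\frac t2e^{tw}\qquad(t,w\in\C).
\end{equation}

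\section{Proof of Theorem \ref{MainTheorem}}\label{Proof}

\subsection{Setup}

By Theorem \ref{Inputs}(1), we may assume that $\psi\in\B$. Fix $\xi\in S^2$, put $\nu=2\ell+1$, and write $\psi=\sum_{|m|\leq\ell}c_mY_\ell^m$, so that $\sum|c_m|^2=1$. We will deduce the theorem from the following bound for the modes with $\ell-m\ll T$.

\begin{proposition}\label{Mass}
If $1\leq T\leq\ell+1$ and $\sigma=1/T$, then
$$e^{-\nu\sigma}\langle A\psi,\psi\rangle=\sum_{|m|\leq\ell}|c_m|^2e^{-(2\ell+1-2m)/T}\ll_\varepsilon\ell^\varepsilon\sqrt{T/\ell}.$$
\end{proposition}

\begin{proof}[Proof of Theorem \ref{MainTheorem}, assuming Proposition \ref{Mass}]
Fix $u\in\gamma_\xi$. Then $u_\theta=e^{-\xi\theta/2}ue^{\xi\theta/2}$ parametrizes $\gamma_\xi$ by arc length, and $Y_\ell^m(u_\theta)=e^{im\theta}Y_\ell^m(u)$. The addition theorem and the Fourier series of the Legendre polynomial $P_\ell$ give
$$\sum_{|m|\leq\ell}|Y_\ell^m(u)|^2e^{im\theta}=\frac{\nu}{4\pi}P_\ell(\cos\theta)=\frac\nu{4\pi}\sum_{j=0}^\ell b_jb_{\ell-j}e^{i(\ell-2j)\theta},\qquad b_j:=4^{-j}\binom{2j}j\ll\frac1{\sqrt{j+1}}.$$
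Comparing coefficients and using Parseval's identity, we obtain
$$\|\psi|_{\gamma_\xi}\|_{L^2}^2=2\pi\sum_{|m|\leq\ell}|c_m|^2|Y_\ell^m(u)|^2\ll\sum_{|m|\leq\ell}|c_m|^2\sqrt{\frac{\ell}{\ell+1-|m|}}.$$
By Proposition \ref{Mass}, the terms with $m\geq0$ and $T\leq\ell+1-m<2T$ contribute $O_\varepsilon(\ell^\varepsilon)$. Sum this over the powers of two $T\leq\ell+1$. The terms with $m<0$ are covered by replacing $\xi$ with $-\xi$.
\end{proof}

\subsection{An orthogonality relation}

Let $\rho>0$, and let $\avg$ denote the average over the circle $|\zeta|=\rho$ in $\C$. For $r>0$, define
$$W_k(r,\zeta):=e^{-r^2-\zeta^2/2}I_k(2r\zeta).$$
The following identity detects $\psi$ among all the elements of $\B$.

\begin{proposition}\label{Orthogonality}
There are functions $h_n(s)\ll e^{-1/s^2}$, depending only on the parity of $n$, such that for all $\varphi\in\B$,
$$\avg\sum_{n\geq1}\lambda_\varphi(n)\lambda_\psi(n)\int_0^\infty h_n(s)\,W_{\nu_\varphi}(s\sqrt n,\zeta)\,\overline{W_\nu(s\sqrt n,\zeta)}\,\frac{\mathrm{d}s}s=\delta_{\varphi,\psi}\,\mathcal L_\psi I_\nu(\rho^2).$$
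\end{proposition}

\begin{proof}
Define
\begin{equation}\label{Taylor}
F_\varphi(z,\zeta):=\sqrt y\sum_{j\geq0}\frac{(\zeta\sqrt{2\pi y})^{\nu_\varphi+2j}}{j!\,(j+\nu_\varphi)!}\,\partial^jf_\varphi(z).
\end{equation}
By \eqref{CK} with $t=2\pi y\zeta^2$, this is an entire function of $\zeta$, and
\begin{equation}\label{Fourier}
F_\varphi(z,\zeta)=\delta_{\nu_\varphi,1}\frac{\sqrt{2\pi}}{24}\,y\zeta e^{-\zeta^2/2}+\sqrt y\sum_{n\geq1}\lambda_\varphi(n)W_{\nu_\varphi}(\sqrt{2\pi ny},\zeta)e(nx).
\end{equation}
We compute the integral of $\Phi(z):=\avg F_\varphi(z,\zeta)\overline{F_\psi(z,\zeta)}$ from each of these two expansions.

By \eqref{Taylor} and Parseval's identity in $\zeta$, the function $\Phi$ is a sum over $p=\nu_\varphi+2j'=\nu+2j$ of constant multiples of $y^{p+1}\partial^{j'}f_\varphi\,\overline{\partial^jf_\psi}$. Both forms here have weight $p+1$. So each term is $\Gamma_0(2)$-invariant, and $z\mapsto-1/(2z)$ multiplies it by $\eta:=\eta_\varphi\eta_\psi$.

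To check convergence, we allow constants to depend on $\varphi$, $\psi$, and $\rho$. For $y\geq1/2$ and $|\zeta|\leq2\rho$, \eqref{Fourier} gives $F_\varphi\ll y$ and $F_\psi\ll e^{-y}$. By Cauchy's estimate, the $p$-th term of $\Phi$ is $O(4^{-p})$ for $y\geq1/2$. The same holds on all of $\HH$, since every orbit of the group generated by $z\mapsto z+1$ and $z\mapsto-1/(2z)$ meets this region. Thus $\Phi$ is bounded and continuous, and we may integrate termwise. By \eqref{RaisedNorm} and Theorem \ref{Inputs}(1),
$$\int_{\Gamma_0(2)\backslash\HH}\Phi\dd\mu=\delta_{\varphi,\psi}\frac{\langle f_\psi,f_\psi\rangle}{\nu!}\sum_{j\geq0}\frac{(2\pi\rho^2)^{\nu+2j}}{(4\pi)^{2j}\,j!\,(j+\nu)!}=\delta_{\varphi,\psi}\,\mathcal L_\psi I_\nu(\rho^2).$$

Next, \eqref{Fourier} and $\nu>1$ give
$$\Phi_0(y)=y\sum_{n\geq1}\lambda_\varphi(n)\lambda_\psi(n)w(ny),\qquad w(y):=\avg W_{\nu_\varphi}(\sqrt{2\pi y},\zeta)\overline{W_\nu(\sqrt{2\pi y},\zeta)},$$
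where $w$ decays exponentially. Insert this in Lemma \ref{Unfolding}. In the part containing $\eta h(2y)$, replace $y$ by $2y$ and use the relation $\eta\lambda_\varphi(n)\lambda_\psi(n)=2\lambda_\varphi(2n)\lambda_\psi(2n)$, which follows from \eqref{AtTwo}. The result is
$$\int_{\Gamma_0(2)\backslash\HH}\Phi\dd\mu=\sum_{n\geq1}\lambda_\varphi(n)\lambda_\psi(n)\int_0^\infty\big(h(y)+2\cdot\mathbf 1_{2\mid n}\,h(4y)\big)w(ny)\frac{\mathrm{d}y}y.$$
It remains to substitute $y=s^2/(2\pi)$ and to take $h_n(s):=2h(y)+4\cdot\mathbf 1_{2\mid n}\,h(4y)\ll e^{-\pi/(2s^2)}$.
\end{proof}

\subsection{An exact formula}

With $\tau$ as in Section \ref{Harmonics}, consider the Gaussian on $B(\R)$ given by
$$G(v,\zeta):=\exp\big(-|v|^2+2\zeta\tau(v)-\zeta^2/2\big).$$

\begin{proposition}\label{Formula}
For all $\rho,\sigma>0$,
$$24\,\nu\,\mathcal L_\psi I_\nu(\rho^2)\,\langle A\psi,\psi\rangle=\avg\ \zeta\sum_{0\neq\alpha\in\bigo}\lambda_\psi(|\alpha|^2)\int_0^\infty h_{|\alpha|^2}(s)\,G(s\alpha,\zeta)\,\overline{W_\nu(s|\alpha|,\zeta)}\dd s.$$
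\end{proposition}

\begin{proof}
By \eqref{Gegenbauer}, for $v\neq0$ we have
$$\sum_{k\geq1}k\,W_k(|v|,\zeta)\,U_{k-1}\big(\tau(v)/|v|\big)=\zeta|v|\,G(v,\zeta).$$
Take $v=s\alpha$ and sum over the $\alpha\in\bigo$ with $|\alpha|^2=n$. For even $k$, the terms $\alpha$ and $-\alpha$ cancel. For $k=2d+1$, we use \eqref{Character} and the fact that $T_n$ vanishes on the orthogonal complement of $H_d^{\bigo^\times}$ to get
$$\sum_{|\alpha|^2=n}U_{2d}\big(\tau(\alpha)/|\alpha|\big)=24\tr(AT_n\mid H_d)=24\sqrt n\sum_{\varphi\in\B\cap H_d}\langle A\varphi,\varphi\rangle\lambda_\varphi(n).$$
Therefore
$$24\sum_{\varphi\in\B}\nu_\varphi\langle A\varphi,\varphi\rangle\,\lambda_\varphi(n)W_{\nu_\varphi}(s\sqrt n,\zeta)=\zeta s\sum_{|\alpha|^2=n}G(s\alpha,\zeta).$$
The formula follows on multiplying Proposition \ref{Orthogonality} by $24\nu_\varphi\langle A\varphi,\varphi\rangle$ and summing over $\varphi$.

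To justify moving the sum over $\varphi$ inside, note that $\tr(A\mid H_d)\leq ke^{k\sigma}$ for $k=2d+1$, and that $k^2\leq e^k$. By \eqref{Generating},
$$\sum_{\varphi\in\B}\nu_\varphi\langle A\varphi,\varphi\rangle\,|W_{\nu_\varphi}(r,\zeta)|\leq e^{-r^2+\rho^2/2}\sum_{k\geq1}e^{k(\sigma+1)}I_k(2r\rho)\ll_{\rho,\sigma}e^{-r^2/2}.$$
Since $\lambda_\varphi(n)\ll n^2$ and $h_n(s)\ll e^{-1/s^2}$, all the sums and integrals converge absolutely.
\end{proof}

\subsection{Gaussian estimates}

From now on, $\rho$ and $X$ are determined by
$$\rho^2\sinh2\sigma=\nu,\qquad X:=\rho^2\cosh2\sigma=\nu\coth2\sigma.$$
To $\zeta=\rho e^{it}$ we attach the quaternion $q:=\rho(\cosh\sigma\cos t-\xi\sinh\sigma\sin t)$.

\begin{lemma}\label{Gaussians}
For $|\zeta|=\rho$, $v\in B(\R)$, $r>0$, and $\nu$ larger than an absolute constant, we have
$$|G(v,\zeta)|=e^{X/2-|v-q|^2},\qquad W_\nu(r,\zeta)\ll\frac{e^{X/2-\nu\sigma}}{1+|q|},\qquad I_\nu(\rho^2)\gg\frac{e^{X-2\nu\sigma}}{\sqrt X}.$$
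\end{lemma}

\begin{proof}
The real part of $\zeta\tau(v)$ is the Euclidean inner product of $v$ and $q$, and $2|q|^2=X+\mathrm{Re}(\zeta^2)$. Completing the square gives the first claim.

Since $\tau(re^{\xi\theta})=r\cos(\theta-i\sigma)$, it follows from \eqref{Generating} that
$$e^{\nu\sigma}W_\nu(r,\zeta)=\frac1{2\pi}\int_{-\pi}^\pi G(re^{\xi\theta},\zeta)e^{-i\nu\theta}\dd\theta.$$
Write $q=|q|e^{\xi\theta_0}$. Then $|re^{\xi\theta}-q|\geq|q|\,|\sin(\theta-\theta_0)|$, so the first claim bounds the integral by $e^{X/2}\int_{-\pi}^\pi e^{-|q|^2\sin^2\theta}\dd\theta\ll e^{X/2}/(1+|q|)$.

Finally, \eqref{Generating} with $\omega=\theta-2i\sigma$ and our choice of $\rho$ give
$$e^{2\nu\sigma-X}I_\nu(\rho^2)=\frac1{2\pi}\int_{-\pi}^\pi e^{-X(1-\cos\theta)}e^{i\nu(\sin\theta-\theta)}\dd\theta.$$
Here $1-\cos\theta\asymp\theta^2$, and the last factor is $1+O(X|\theta|^3)$ because $\nu\leq X$. The term $1$ contributes $\asymp X^{-1/2}$, while the error contributes $O(X^{-1})$. As $X\geq\nu$ is large, the third claim follows.
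\end{proof}

We also need to count the lattice points that the Gaussian meets as $s$ varies.

\begin{lemma}\label{Tube}
For $0<\varepsilon<1$ and any $q\in B(\R)$,
$$\sum_{0\neq\alpha\in\bigo}|\alpha|^\varepsilon\int_0^\infty e^{-|s\alpha-q|^2-1/s^2}\dd s\ll_\varepsilon(1+|q|)^\varepsilon.$$
\end{lemma}

\begin{proof}
Put $K=1+|q|$, and let $\delta(\alpha)$ be the distance from $\alpha$ to a fixed line through $0$ and $q$. With $a=|s\alpha-q|$ and $b=1/s$, we have $|\alpha-bq|=ab$. Hence $\delta(\alpha)\leq ab$ and $|\alpha|\leq K(ab+b)$, so
$$\delta(\alpha)+|\alpha|/K\leq2ab+b\leq a^2+2b^2+1.$$
It follows that $e^{-a^2-b^2}\ll e^{-a^2/2}e^{-\delta(\alpha)/2}e^{-|\alpha|/(2K)}$. Also, $\int_0^\infty e^{-a^2/2}\dd s\ll1/|\alpha|$.

If $n\leq|\alpha|<n+1$, then $\alpha$ lies within $2\delta(\alpha)+1$ of one of the two points of norm $n$ on the line. So the sum of $e^{-\delta(\alpha)/2}$ over these $\alpha\in\bigo$ is $O(1)$. Altogether, the sum in the lemma is
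\[\ll\sum_{n\geq1}n^{\varepsilon-1}e^{-n/(2K)}\ll_\varepsilon K^\varepsilon.\qedhere\]
\end{proof}

\subsection{Final estimates}

\begin{proof}[Proof of Proposition \ref{Mass}]
The left hand side is at most $1$, so we may assume that $\ell$ is large. Let $0<\varepsilon<1$, and take absolute values in Proposition \ref{Formula}. By Theorem \ref{Inputs}(2) and Lemmas \ref{Gaussians} and \ref{Tube},
$$\nu\,\mathcal L_\psi\frac{e^{X-2\nu\sigma}}{\sqrt X}\langle A\psi,\psi\rangle\ll_\varepsilon\rho\,e^{X-\nu\sigma}\int_0^{2\pi}(1+|q|)^{\varepsilon-1}\dd t\ll_\varepsilon\rho^\varepsilon e^{X-\nu\sigma},$$
where the last step uses $|q|\geq\rho|\cos t|$. Now $\rho^2\leq X=\nu\coth(2/T)\ll\ell T\ll\ell^2$, and $\mathcal L_\psi\gg_\varepsilon\ell^{-\varepsilon}$ by Theorem \ref{Inputs}(3). We conclude that
$$e^{-\nu\sigma}\langle A\psi,\psi\rangle\ll_\varepsilon\frac{\rho^\varepsilon\sqrt X}{\nu\,\mathcal L_\psi}\ll_\varepsilon\ell^{2\varepsilon}\sqrt{T/\ell}.$$
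None of the implied constants depends on $\xi$. This proves Proposition \ref{Mass}, and with it Theorem \ref{MainTheorem}.
\end{proof}

\end{document}
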